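\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}

\def\QQ{{\mathbb Q}}\def\AA{{\mathbb A}}\def\CC{{\mathbb C}}\def\ZZ{{\mathbb Z}}
\def\TT{{\mathbb T}}\def\II{{\mathbb I}}\def\GG{{\mathbb G}}
\def\cE{{\mathcal E}}\def\cP{{\mathcal P}}\def\cW{{\mathcal W}}\def\cY{{\mathcal Y}}
\def\fz{{\mathfrak z}}\def\fa{{\mathfrak a}}\def\fm{{\mathfrak m}}\def\fp{{\mathfrak p}}
\def\bP{{\mathbf P}}\def\bM{{\mathbf M}}\def\bN{{\mathbf N}}
\def\bQ{{\mathbf Q}}\def\bL{{\mathbf L}}\def\bU{{\mathbf U}}
\def\GL{{\mathrm{GL}}}\def\SL{{\mathrm{SL}}}\def\UU{{\mathrm U}}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Frob}{Frob}\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\supp}{supp}

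\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}

\title{On the Irreducibility of Automorphic Galois Representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the $p$-adic Galois representation attached to a regular algebraic cuspidal automorphic representation $\pi$ of $\GL_n$ over a totally real or CM field is irreducible whenever it satisfies local-global compatibility. There is no self-duality assumption and no condition on $n$, on $p$, on the weight or on the residual representation. If the local parameters of $\pi$ have trivial monodromy operators, for instance if $\pi$ has level one, this gives irreducibility at every prime unconditionally. We also deduce a big image theorem in every odd prime dimension.
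\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}

The Langlands program predicts that the Galois representations attached to a cuspidal automorphic representation are irreducible. Every finer question about their images depends on this. For example, Shavali's description of the image for $\GL_3$ \cite{Sh1} starts from an irreducibility theorem of B\"ockle and Hui, and his conjectural description for $\GL_n$ takes irreducibility as an assumption.

Let $K$ be a totally real or CM field and $\pi$ a regular algebraic cuspidal automorphic representation of $\GL_n(\AA_K)$. For each prime $p$ and each $\iota:\overline\QQ_p\simeq\CC$ there is a semisimple representation $\rho_{\pi,\iota}:G_K\to\GL_n(\overline\QQ_p)$ attached to $\pi$ \cite{HLTT,Sc}. Ribet proved its irreducibility for modular forms \cite{Ri}. When $\pi$ is polarizable, irreducibility is known for a positive density of primes \cite{PT}, for almost all primes if $n\le6$ \cite{Hui}, and for a density one set of primes if $4\nmid n$ and $7\nmid n$ \cite{FW}; see also \cite{Dai}. Beyond $n=2$, the known results without self-duality include the cases $n=3$ \cite{BH} and $n=4$ \cite{Sh2} over totally real fields. Our goal is to treat all $n$ and all $p$.

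By Varma \cite{Va} and A'Campo, Hevesi, Thorne and Whitmore \cite{AHTW1}, the representation $\rho_{\pi,\iota}$ is de Rham with distinct Hodge--Tate weights, and at every finite place its Weil--Deligne representation has the same semisimplification as the parameter of $\pi_v$. Call a de Rham representation \emph{generic} if, at every finite place and after every finite extension of the local field, its Weil--Deligne representation has no non-zero morphism to its Tate twist. Our main result is the following.

\begin{theo}\label{main}
Let $K$ be totally real or CM and let $\pi$ be a regular algebraic cuspidal automorphic representation of $\GL_n(\AA_K)$. Let $p$ and $\iota$ be arbitrary. If $\rho_{\pi,\iota}$ is generic, then it is irreducible.
\end{theo}

Since $\pi_v$ is generic and essentially unitary, its parameter is a sum of pure Weil--Deligne representations whose weights differ by less than $2$. So full local-global compatibility implies the hypothesis. If the parameters have trivial monodromy operators, then compatibility up to semisimplification already implies it.

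\begin{cor}\label{cor1}
Assume that the parameter of $\pi_v$ has trivial monodromy operator for every finite place $v$. Then $\rho_{\pi,\iota}$ is irreducible for every $p$ and every $\iota$.
\end{cor}

\begin{cor}\label{cor2}
Assume moreover that $K$ is totally real, that $n$ is an odd prime and that $\pi$ is not essentially self-dual. Then for every $p$ and $\iota$ the Zariski closure of the image of $\rho_{\pi,\iota}$ contains $\SL_n$.
\end{cor}

The last statement is the input from which \cite{Sh1} computes the image, up to openness, in terms of extra-twists. We do not prove that $\rho_{\pi,\iota}$ is always generic. For a non-polarizable $\pi$ with non-trivial local monodromy, Theorem \ref{main} reduces the irreducibility conjecture to local-global compatibility, but does not settle it.

\bigbreak
\noindent\textbf{Methods.} Write $\rho=\rho_{\pi,\iota}=\bigoplus r_i$. We show that each $r_i$ becomes automorphic over a solvable extension, which is only possible if there is one summand. As in \cite{HLTT,Sc,ACC,CN}, we pass to the boundary of the Shimura variety of $\UU(n,n)$. We use parabolic Hida families in which a twist of $\rho$ is the subrepresentation at half of the $p$-adic places and the quotient at the other half. The classes coming from $\pi$ then lie on both sides of the middle degree, and this forces a family of cusp forms through the reducible point.

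We patch at this point in characteristic zero, following \cite{Pan,NT,AHTW2}, with the parahoric Taylor--Wiles primes of \cite{Th1}. An argument with pseudodeformations in the style of \cite{Th2}, combined with Mather's idea of infinitesimal stability, puts the deformation space in an explicit form. Near a point where $r_i$ splits off, the Galois action cuts the middle cohomology into modules of covariants for $\GG_m$. There are too many of them for all to be Cohen--Macaulay (compare \cite{VdB}), so the point must come from the boundary.

This works only if certain Euler characteristics vanish, and they need not, because the Hodge--Tate weights of $r_i$ are not known to be symmetric. To correct them we tensor with an induced character, as in Harris' tensor product trick \cite{Ha}. The key observation is that $\bigoplus r_i\otimes\Ind\psi$ is induced in several ways: each $r_i$ can be paired with its own conjugate of $\psi$.

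\bigbreak
\noindent\textbf{The structure of this paper.} Section \ref{S2} describes the deformation space of a reducible polarized representation. Section \ref{S3} sets up the patched cohomology of $\UU(N,N)$ and studies its boundary. In Section \ref{S4} we remove one constituent from an automorphic point. In Section \ref{S5} we choose the twist and prove the results above.

\section{Deformations of Reducible Representations}\label{S2}

This section is purely Galois-theoretic. The coefficient field $E/\QQ_p$, with integers $\mathcal O$, is always large enough. We write $\epsilon$ for the cyclotomic character, of Hodge--Tate weight $-1$.

Let $F$ be a CM field with $f=[F^+:\QQ]\ge6$. Let $S$ be a finite set of rational primes containing $p$ and those ramified in $F$, each of which splits in an imaginary quadratic subfield of $F$. Fix such a subfield $F_0$ for $p$, and let $\cW$ be the set of places of $F$ above one $p$-adic place of $F_0$. We assume given a partition $\cW=\cW_1\sqcup\cW_2$ into two sets of total degree $f/2$.

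Put $\tau^*=\tau^{c,\vee}\otimes\epsilon^{-1}$. A representation $\sigma$ of $G_F$ is \emph{polarized} if it carries a perfect symmetric pairing with $\langle\sigma(g)x,\sigma(cgc)y\rangle=\epsilon(g)^{-1}\langle x,y\rangle$.

\subsection{Good points}
Consider a polarized representation, unramified outside $S$, of the form
$$\sigma_0=\bigoplus_{i=1}^k(\tau_i\oplus\tau_i^*),\qquad n_i=\dim\tau_i,\qquad N=\sum n_i .$$
We write $\tau_{i^*}=\tau_i^*$, and $x,y$ will run over $\{1,1^*,\dots,k,k^*\}$.

\begin{defi}\label{good}
We call $\sigma_0$ a \textbf{good point} if the following hold.
\begin{enumerate}
\item[(G1)] Each $\tau_x$ is absolutely irreducible on $\ker\epsilon$, and some element of $\sigma_0(\ker\epsilon)$ has $2N$ distinct eigenvalues.
\item[(G2)] $H^0(F_w,\ad\sigma_0(1))=0$ for $w$ above $S\setminus\{p\}$, and for $w$ above some prime $\ell\notin S$ that splits completely in $F$.
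\item[(G3)] For $w\in\cW$ we are given an ordered decomposition $\sigma_0|_{G_{F_w}}=\bigoplus_jV_{w,j}\otimes\kappa_{w,j}$ into \emph{layers}. Each $V_{w,j}$ is de Rham and generic with distinct Hodge--Tate weights. The $\kappa_{w,j}$ are characters whose Sen weights at each embedding are distinct modulo $\ZZ$. An initial segment of the layers adds up to $\bigoplus\tau_i$ if $w\in\cW_1$, and to $\bigoplus\tau_i^*$ if $w\in\cW_2$.
\end{enumerate}
\end{defi}

A \emph{subsum} $\bigoplus_{i\in J}(\tau_i\oplus\tau_i^*)$ of a good point is good. After choosing uniformizers, we may regard $\kappa_{w,j}$ as a character of $\mathcal O_{F_w}^\times$ modulo torsion. Let $\Lambda$ be the Iwasawa algebra over $\mathcal O$ of the product of these groups over all $(w,j)$, and let $\widehat\Lambda$ be the completion of $\Lambda[1/p]$ at the given characters. A representation over a $\Lambda$-algebra is \emph{ordinary} if at each $w\in\cW$ it has an increasing filtration whose $j$-th graded piece is the twist, by the $(w,j)$-th universal character, of a de Rham representation with the Hodge--Tate weights of $V_{w,j}$.

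\subsection{Taylor--Wiles primes}
Limits over $\nu\in\mathbb N$ are taken along a fixed non-principal ultrafilter. A \emph{Taylor--Wiles prime} is a sequence $v=(v_\nu)$ of places of $F$ of degree one, prime to $S$ and $\ell$, whose norms tend to $1$ in $\ZZ_p$, together with an eigenvalue $\alpha_v$ of $\lim\sigma_0(\Frob_{v_\nu})$. Let $Q$ be a finite set of these, with distinct residue characteristics.

Fix a finite Galois extension of $F^+$, containing $F$ and unramified outside $S$, over which $\sigma_0$ and $\epsilon$ have pro-$p$ image. Take its maximal pro-$p$ extension unramified outside $S$ and the places of $F^+$ below $Q_\nu$. The resulting Galois groups over $F^+$ have boundedly many generators, so they converge as quotients of one finitely generated free profinite group. Let $\Gamma$ be the subgroup of index two in the limit that corresponds to $F$. Each $v\in Q$ gives commuting elements $\varphi_v,t_v\in\Gamma$, a Frobenius and a generator of inertia. By Chebotarev's theorem, every element of $\Gamma\cap\ker\epsilon$ is the Frobenius of a new Taylor--Wiles prime.

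Selmer groups are defined by reducing a lattice modulo $p^j$, passing to the limit in $\nu$ and then in $j$, and inverting $p$. For fixed $j$ the groups involved have bounded order, so Poitou--Tate duality and the Greenberg--Wiles formula remain valid.

Fix a formally smooth quotient $\Lambda'$ of $\widehat\Lambda$; unless we say otherwise, $\Lambda'=\widehat\Lambda$. Put
$$\Omega=\Lambda'[[x_v:v\in Q]],\qquad D=\dim\Omega .$$
We consider polarized ordinary lifts $\sigma$ of $\sigma_0$, as representations of $\Gamma$ over Artinian $\Omega$-algebras, such that $\sigma(t_v)=\exp(x_ve_v)$. Here $e_v$ is the spectral projector of $\sigma(\varphi_v)$ belonging to $\alpha_v$. All local conditions are formally smooth. This is clear at $Q$, and follows from (G2) at $S\setminus\{p\}$. At $p$, the condition on Sen weights makes the filtration unique and the extensions between layers unobstructed, and the de Rham deformations of $V_{w,j}$ are unobstructed by \cite[Theorem D]{Al}.

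The automorphism group of $\sigma_0$ is $T=\GG_m^k$. Let $R$ be the ring of a $T$-stable slice to the orbit of $\sigma_0$ in the space of lifts, and let $R_0=R^T$. By Luna's slice theorem and the invariant theory of the orthogonal group \cite{Pr}, $R_0$ is topologically generated over $\Omega$ by traces, and the $R_0$-algebra generated by $\sigma(\Gamma)$ is
$$\cE=M_{2N}(R)^T=\bigoplus_{x,y}\Hom(\tau_y,\tau_x)\otimes R_{xy},$$
where $R_{xy}=R_{y^*x^*}$ is a weight space of $R$. We write $\mu=xy$, for $x\ne y$, for the corresponding character of $T$.

The usual obstruction theory \cite[\S2.2]{CHT} gives $R=E[[B]]/(\Theta)$. Here $B$ is the Selmer group, $Y$ is dual to the dual Selmer group, and $\Theta:B\to Y$ is an equivariant formal map. The weight spaces $B_\mu,Y_\mu$ do not depend on $Q$, and $\dim Y$ is bounded independently of $Q$. We write $b$ for the coordinates on $\bigoplus B_\mu$, and put $\chi_\mu=\dim B_\mu-\dim Y_\mu$.

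Order the Sen weights of $\sigma_0$ at each embedding of $F$ first by layers and then by size, using the dual filtration at the conjugates of the places in $\cW$. For $y\neq x,x^*$ the Greenberg--Wiles formula reads
\begin{equation}\label{GW}
\chi_{xy}=\sum_{F\to\overline\QQ_p}\#\{(h,h'):h<h'\}-fn_xn_y,
\end{equation}
where $h$ and $h'$ run over the weights of $\tau_x$ and $\tau_y$. For $y=x^*$ one sums only over the embeddings belonging to $\cW$ and subtracts $fn_x(n_x-1)/2$. By (G3) we get, for $i\ne j$,
\begin{equation}\label{chi}
\chi_{ij}=-\chi_{ji},\qquad\chi_{ij^*}=\chi_{i^*j}=0,\qquad\chi_{ii^*}=\chi_{i^*i}=a_i:=n_if/2,
\end{equation}
and $\dim B-\dim Y=D+k$. We call $\sigma_0$ \textbf{balanced} if all $\chi_{ij}$ vanish, and \textbf{complete} if all $B_{ij}$ are non-zero. Both conditions are empty when $k=1$.

A prime $\xi$ of $R$ or $R_0$ defines a partition of the indices, with $x\sim y$ if $R_{xy}R_{yx}\not\subset\xi$. Its classes correspond to the irreducible constituents of the semisimple representation $\sigma_\xi$ at $\xi$. The partition, or the prime, is \emph{elliptic} if every class is stable under $*$.

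A subset of $Q$ is \emph{spanning} if its projectors $e_v$ span $\prod_x\End(\tau_x)$ at the closed point. Such sets exist by (G1), since semisimple elements are dense in a reductive group. A prime $\xi$ is \emph{large} if $x_v\notin\xi$ for all $v$ in some spanning subset.

\begin{lemma}\label{Lie}
The $\Gamma$-conjugates of the $e_v$, for $v$ in a spanning set, generate $\cE$ as a Lie algebra over $R_0$.
\end{lemma}
\begin{proof}
The Lie algebra $\mathfrak g$ they generate surjects onto $\prod\End(\tau_x)$. Choose $X\in\mathfrak g$ whose reduction is diagonal with entries linearly independent over $\QQ$, and diagonalize $X$ by an element of $\cE^\times$. Decomposing under $\ad X$ shows that $\mathfrak g$ is the sum of its diagonal part and its individual off-diagonal entries. By Nakayama's lemma it contains the diagonal blocks of $\cE$. A Lie algebra of this shape is an associative algebra. Let $p_x$ be the idempotent of the block $x$. For $g\in\Gamma$ the algebra $\mathfrak g$ contains $\sigma(g)p_x\sigma(g)^{-1}p_x$, and $p_x\sigma(g)^{-1}p_x$ is invertible in its block. Hence $\sigma(g)p_x\in\mathfrak g$ for all $x$, and $\mathfrak g=\cE$.
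\end{proof}

\subsection{The components of the deformation space}

\begin{prop}\label{geom}
Let $\sigma_0$ be good and complete. Every set of Taylor--Wiles primes is contained in a set $Q$ with the following properties.
\begin{enumerate}
\item[(i)] For each elliptic partition $\cP$, the primes of $R_0$ with partition $\cP$ form a non-empty irreducible set, whose closure $\cY_\cP$ has dimension $D$. The locus where $i\not\sim i^*$ has dimension at most $D-2a_i+1$.
\item[(ii)] Assume that $\sigma_0$ is balanced. For each elliptic $\cP$ and each $i$ there is a large prime $\fz\in\cY_\cP$ whose partition arises from $\cP$ by splitting off $\{i\}$ and $\{i^*\}$, such that $R_{0,\fz}$ is reduced, and such that $R_{ii^*}$ and $R_{i^*i}$ are generated at $\fz$ by $a_i+1$ and $a_i$ elements respectively.
\end{enumerate}
\end{prop}

\begin{proof}
Add $C$ disjoint spanning sets to the given set, where $C$ will be chosen in Step 2, and call the result $Q_1$.

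\smallskip\emph{Step 1: the Jacobian.} We find $Q=Q_1\sqcup Q_2$ such that the derivative
$$d\Theta:(B\otimes R)^T\longrightarrow(Y\otimes R)^T$$
is surjective at all primes coming from large primes for $Q_1$. In this step $R_0$, $\cE$ and $\Gamma$ refer to $Q_1$.

Take coefficients in an equivariant module $I$ of finite length. The kernel of $d\Theta$ is then the space of equivariant derivations into $I$. Its dimension is $h^1-h^0+k\dim I^T$, where $h^1$ is the dimension of the Selmer group of $(\ad\sigma\otimes I)^T$. By the Greenberg--Wiles formula, the dimensions of the cokernel and of the dual Selmer group differ by a function of $I$ that is additive in exact sequences. It vanishes on characters of $T$, hence always. So for $\fa\subset R_0$ of finite colength, the cokernel modulo $\fa$ has the dimension of the dual Selmer group of $\cE/\fa\cE$.

Let $\cE^\vee$ be the Matlis dual of $\cE$. This dual Selmer group embeds in the $\fa$-torsion of the Artinian module $H^1(\Gamma,\cE^\vee(1))$. A new prime with Frobenius $g$ and projector $e$ imposes the condition that $\phi(g)$ vanish on $R_0e$. Finitely many such conditions imply all of them; let $Q_2$ realize these, and let $\mathcal S$ be the submodule they define.

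Let $\Gamma'\subset\ker\epsilon$ be the preimage of the identity component of the Zariski closure of $\sigma_0(\ker\epsilon)$, and let $\cE'$ be the $R_0$-algebra generated by $\sigma(\Gamma')$. It contains the conjugates of $x_ve_v$ for $v\in Q_1$. By Lemma \ref{Lie}, $r\cE\subset\cE'$, where $r$ is a power of the product of the $x_v$ over any given spanning set. We claim that $r^3\mathcal S=0$.

For a cocycle $\phi$ with class in $\mathcal S$ put $\delta(g)=\phi(g)\sigma(g)$, so that
$$\delta(gh)=\delta(g)\sigma(h)+\epsilon(g)\sigma(g)\delta(h).$$
If $\epsilon(g)=1$ and $\sigma_0(g)$ has distinct eigenvalues, then $\sigma(g)$ is an $R_0$-linear combination of its spectral projectors, so $\delta(g)(1)=0$. By Zariski density this holds on a whole coset $\Gamma'g_0$, with $g_0$ as in (G1). Apply it to $jag_0$, where $a\in R_0[\Gamma']$ and $j\in\ker(R_0[\Gamma']\to\cE')$. We find that $\delta(j)$ vanishes on $\cE'\sigma(g_0)\supset r\cE$. So $\delta'=r\delta$ defines a derivation of $\cE'$.

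Choose $h\in\Gamma$ with $\epsilon(h)\ne1$, and let $\tilde h=r\sigma(h)\in\cE'$. For $g\in\Gamma'$, apply $\delta'$ to the identities $hg=(hgh^{-1})h$ and $\tilde h\sigma(g)=\sigma(hgh^{-1})\tilde h$. Comparing the results gives
$$r(\epsilon(h)-1)\delta'(g)=\sigma(g)m-m\sigma(g),\qquad m=\sigma(h)^{-1}\big(r\delta'(h)-\delta'(\tilde h)\big).$$
Hence $r^2\phi$ comes from $H^1(\Gamma/\Gamma',(\cE^\vee)^{\Gamma'}(1))$. Multiplication by $r$ maps $(\cE^\vee)^{\Gamma'}$ into $(\cE^\vee)^\Gamma$. The module $(\cE^\vee)^\Gamma(1)$ has no cohomology over $\Gamma/\Gamma'$, because that group has a central element with $\epsilon\ne1$. This proves the claim.

Now let $\xi\not\ni r$ be a prime and take $\fa=\xi+\fm^j$. The length of $\mathcal S[\fa]$ grows more slowly with $j$ than that of $R_0/\fa$. So $\xi$ is not in the support of the cokernel.

\smallskip\emph{Step 2: a common point.} Fix a partition $\cP$ whose classes are permuted by $*$. Call $\mu=xy$ \emph{inner} if $x\sim y$, and \emph{crossing} otherwise. Let $\Sigma_\cP\subset\Spec R$ be the locus where the crossing coordinates vanish and the partition is $\cP$. It maps onto the set of primes of $R_0$ with partition $\cP$.

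The closure of any component of $\Sigma_\cP$ has codimension at most $\dim Y+\sum\dim B_\mu$ in the regular scheme $\Spec E[[B]]$. So the intersection of two such closures with the locus $b=\partial\Theta/\partial b=0$ has codimension at most a constant $c_0$ independent of $Q$. After imposing $x_v=0$ for $v\in Q_2$, it has dimension at least $\#Q_1-c_0$. The primes that are not large for $Q_1$ form a set of dimension at most $c_1+\#Q_1-C$, where $c_1$ is the dimension of $R$ for $Q=\emptyset$. Take $C>c_0+c_1$. Then the intersection contains a prime $z$ that is large for $Q_1$, and it suffices to prove our assertions locally at such a $z$.

\smallskip\emph{Step 3: the local model.} Let $\Bbbk$ be the residue field of $z$. Taylor expansion is a flat equivariant map $E[[B]]_z\to\Bbbk[[B]]$, so we may work in the target. By Step 1, the equations of weight zero can be solved for some of the invariant coordinates, and we eliminate them.

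Let $U$ be spanned by a minimal set of monomial generators for the module of equivariant polynomial maps $\bigoplus B_\mu\to\bigoplus Y_\mu$. Then $\Theta=u(b)$ for an invariant function $u$ with values in $U$, and $u_0=u(0)$ has no linear part. By Step 1, $U$ is spanned by the image of $du$ and by the classes of finitely many expressions $\partial\Theta+A\Theta$, where $\partial$ is an equivariant vector field in $b$ and $A$ is an equivariant matrix. For each of them adjoin a new invariant variable $t$, and replace $b$ by $b+t\partial b$ and $\Theta$ by $(1+tA)\Theta$. This makes $du$ surjective. So, up to adjoining variables, our ring is
\begin{equation}\label{model}
\Bbbk[[y,u-u_0,b]]/(u(b)),
\end{equation}
where $y$ denotes further invariant coordinates.

\smallskip\emph{Step 4: proof of (i).} On $\Sigma_\cP$ the crossing equations vanish identically. For each inner $\mu$ some monomial of weight $\mu$ is non-zero, so the inner equations are independent linear conditions on $u$. Thus $\Sigma_\cP$ is regular. Without the adjoined variables, its dimension is
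$$D+k-\sum_{\mu\text{ crossing}}\chi_\mu=D+k-\sum_{i\not\sim i^*}2a_i .$$
The $T$-orbits in it are closed of dimension $k-s$, where $2s$ is the number of classes not stable under $*$. This gives the dimension statements.

Let $\cP$ be elliptic. It remains to show that $\Sigma_\cP$ is non-empty and connected in (\ref{model}). We use points with values in the maximal ideal of a completed algebraic closure of $\Bbbk((\varpi))$; every component contains one. By completeness and (\ref{chi}), $B_\mu=0$ implies $Y_\mu=0$. For each inner $\mu$ with $B_\mu\ne0$, choose a coordinate $\beta_\mu$ on $B_\mu$, and let $\lambda_\mu\in Y_\mu$ be the coefficient of $\beta_\mu$ in $u$.

For $\varrho<1$, let $Z_\varrho$ be the set of solutions on which the crossing coordinates vanish, $|\beta_\mu|=\varrho$, and all coordinates have size at most $\varrho$. The equations just determine the $\lambda_\mu$, so $Z_\varrho$ is a product of discs and circles. It is connected, and it lies in $\Sigma_\cP$ by completeness.

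Given a point $(y,u,b)$ of $\Sigma_\cP$, take $\varrho$ larger than all its coordinates. Let $b(t)$ be obtained by adding $t$ to every $\beta_\mu$, and replace $\lambda_\mu$ by
$$\lambda_\mu-u(b(t))_\mu/(\beta_\mu+t).$$
Since $u(b)=0$ and $u_0$ has no linear part, $|u(b(t))|\le\varrho|t|$ for $|t|\le\varrho$. So we get a family of solutions over the connected affinoid $\{|t|\le\varrho,\ |t|\le|\beta_\mu+t|\text{ for all }\mu\}$. Outside finitely many $t\neq0$ it lies in $\Sigma_\cP$, and it joins the given point to $Z_\varrho$. This proves (i).

\smallskip\emph{Step 5: proof of (ii).} Let $\cP'$ be the refined partition and take a point of $Z_\varrho$ for $\cP'$. For $\mu$ crossing, the linear coefficients $L_\mu\in\Hom(B_\mu,Y_\mu)$ of $u$ can be changed freely. The Jacobian in the crossing directions is $\bigoplus L_\mu+O(\varrho)$, and it is block diagonal for the characters of the stabilizer. Take each $L_\mu$ to be $\lambda$ times a diagonal matrix of maximal rank with entries $0,1$, where $\varrho<|\lambda|<1$. The blocks for $ii^*$ and $i^*i$ are then surjective, with kernels of dimension $a=a_i$. The other blocks are invertible, since $\sigma_0$ is balanced.

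If $\{i,i^*\}$ is a class of $\cP$, a slice at this point is smooth. Its non-invariant coordinates are $b_1,\dots,b_a$ of weight $2$ and $c_1,\dots,c_a$ of weight $-2$ for the $i$-th factor of $T$, and (ii) follows.

Otherwise choose $j\ne i$ in the class of $i$, and vary one diagonal entry of $L_{ij}$. The determinant of the corresponding block has a simple zero at a value of size at most $\varrho$. At that point the slice has one more coordinate $e$, of weight $1$, and one equation $eG=0$. Here $G$ is invariant and is a coordinate on the fixed locus. The slice is reduced, and its component $G=0$ has generic partition $\cP$. The covariants of weight $2$ are generated by $b_1,\dots,b_a,e^2$, and those of weight $-2$ by $c_1,\dots,c_a$. The image $\fz$ of our point specializes to that of $z$, so it is large.
\end{proof}

\begin{rem}\label{variant}
Let $F/F^\flat$ be a cyclic extension of CM fields, and assume that some $g_0\in G_F\cap\ker\epsilon$ has distinct eigenvalues on $\Ind_F^{F^\flat}\sigma_0$. We may then use Taylor--Wiles primes $v$ of $F^\flat$ that split in $F$, and impose the condition at $v$ on $\Ind\sigma$, so that the places above $v$ share one variable $x_v$. Proposition \ref{geom}(i) holds in this setting with the same proof. In Step 1 one defines $\Gamma'$ by means of $\Ind\sigma_0$ and uses only elements with distinct eigenvalues on $\Ind\sigma_0$.
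\end{rem}

\section{Ordinary Cohomology of $\UU(N,N)$}\label{S3}

In this section we attach patched complexes to a good point $\sigma_0$ with $N\ge2$.

\subsection{Known results}
Let $X$ be the Shimura variety of the quasi-split unitary group $\UU(N,N)$ over $F^+$. It has dimension $d=N^2f$. Levels are neat, and hyperspecial outside $S$ and the Taylor--Wiles places. Call a Galois representation \emph{classical} if it is attached to a regular algebraic isobaric sum of conjugate self-dual cuspidal representations, normalized so that $\sigma\simeq\sigma^*$. Call it \emph{cuspidal} if there is one summand. Classical representations are polarized \cite{BC} and satisfy local-global compatibility \cite{Ca}. Let $\Delta$ be the Hecke operator $\prod_{w|\ell}\prod_{i\ne j}(\alpha_{w,i}/\alpha_{w,j}-\ell)$, written in terms of Satake parameters. It is non-zero at $\sigma_0$ by (G2). We use the following theorems.

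\begin{enumerate}
\item[(A1)] An eigensystem with $\Delta\ne0$ in the interior cohomology of an algebraic local system on $X$ is classical, compatibly with base change at the places we use \cite{La,Shin}. Conversely, a regular algebraic conjugate self-dual cuspidal representation unramified outside $S$ descends to $\UU(N,N)$, with any member of the discrete series packet at infinity (\cite[\S5]{La}, \cite[Theorem 2.5.2]{Mok}).
\item[(A2)] A fixed non-zero multiple of a fixed power of $\Delta$ kills $H^q(X,\mathcal A)$ for $q<d$ and $H^q_c(X,\mathcal A)$ for $q>d$, for all levels hyperspecial at $\ell$ and all finite $p$-primary modules $\mathcal A$ for the level away from $\ell$. For constant coefficients this is \cite[\S2.2]{AHTW1}. The general case follows by Hochschild--Serre and duality.
\item[(A3)] Eigensystems in the $p$-primary torsion cohomology of $\GL_m$ over $F$, and of $\UU(m,m)$, have Galois determinants, modulo nilpotent ideals of bounded exponent \cite{Sc}.
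\item[(A4)] Let $\widetilde F$ be the Galois closure of $F$, and $\Phi$ the set of $F_0$-embeddings $F\to\widetilde F$. Put $W(\sigma)=\bigotimes_{\gamma\in\Phi}\bigwedge^N\sigma^\gamma$, twisted by a product of powers of $\epsilon$ and the $\det\sigma^\gamma$ that depends only on normalizations. On the $\sigma$-part of interior cohomology, each $g\in G_{\widetilde F}$ is killed by its characteristic polynomial on $W(\sigma)$. This is the congruence relation \cite{We,DHKZ} together with Chebotarev's theorem. If $\sigma$ is cuspidal, every Hodge--Tate weight of $W(\sigma)$ occurs in this part, by (A1) and \cite{LLZ}.
\end{enumerate}

\subsection{Families and patching}
Let $\bQ=\bL\bU\subset\prod_{w\in\cW}\GL_{2N}(F_w)$ be the parabolic subgroup whose blocks correspond to the layers. Let $V$ be the algebraic representation of $\bL$ given by the Hodge--Tate weights of the $V_{w,j}$. Fix a level away from $p$ and an open compact subgroup of $\bL$. We use $\bQ$-ordinary Hida theory with coefficients in $V$, twisted by the universal characters of the determinants of the blocks; see \cite[\S\S2.2, 3.1]{CN}. It gives perfect complexes over $\Lambda$ for compactly supported, usual and boundary cohomology.

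A weight is \emph{classical} if it is algebraic and the Hodge--Tate weights increase from each layer to the next with large gaps. Such weights are Zariski dense. At these weights the complexes compute the ordinary part of the cohomology of an algebraic local system, and ordinarity on the automorphic side is equivalent to ordinarity of the Galois representation.

By (A2), the image of $H^d_c\to H^d$ becomes $\Lambda$-torsion-free after inverting $p\Delta$. Let $\TT$ be the $\Lambda$-algebra generated by the unramified Hecke operators at split places on this module. It is finite over $\Lambda$. By (A1) it is reduced, with a dense set of classical points. A \emph{family} is an irreducible component of $\Spec\TT$, for some level. It is \emph{cuspidal} if its cuspidal points are dense.

\begin{defi}
A good point with all $n_i\ge2$ is \textbf{automorphic} if it is a direct sum of subsums each of which lies, with its given weight, on a cuspidal family.
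\end{defi}

\begin{lemma}\label{closure}
Assume all $n_i\ge2$. Let $\II$ be a domain, finite over $\Lambda$, with a determinant of $G_{F,S}$ that specializes to $\sigma_0$ and its weight. Assume that the classical ordinary points of classical weight and bounded conductor are dense in $\Spec\II$. Then $\sigma_0$ is automorphic. If the non-cuspidal ones are dense, then $\sigma_0$ is the sum of two automorphic subsums.
\end{lemma}
\begin{proof}
We use induction on $k$. Suppose that the non-cuspidal points are dense. After a finite extension of $\II$, the determinant is a sum of absolutely irreducible ones, and these remain irreducible on an open set. On a dense set of points they are grouped into isobaric summands in the same way. This splits the determinant into two parts, which specialize to subsums of $\sigma_0$. Each part is ordinary for the layers of its subsum, as one sees by factoring the Sen polynomial. So induction applies.

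If the cuspidal points are dense, then (A1) and (A2) show that a dense set of them are points of $\TT$ for one level. Hence $\sigma_0$ lies on a family. Either this family is cuspidal or the first case applies to it.
\end{proof}

Now let $Q$ be a set of Taylor--Wiles primes, and let $m_v$ be the multiplicity of $\alpha_v$. At $v_\nu$ take the parahoric level of type $(m_v,2N-m_v)$. Twist by the universal character of the $p$-part of $k(v_\nu)^\times$, through the determinant of the first block, and take ordinary parts there too. The Hecke algebra $\mathcal H_\nu$ now also contains the coefficients of a factorization $P_vP'_v$ of the Hecke polynomial. Reduce the complexes modulo powers of the maximal ideal, take ultraproducts, and pass to the inverse limit. We obtain bounded flat complexes over $\Lambda[[\ZZ_p^Q]]$, on which $\mathcal H=\prod_\nu\mathcal H_\nu$ acts up to homotopy. Complete them to $\Omega$. The point $\sigma_0$, with $P_v=(X-\alpha_v)^{m_v}$, defines a maximal ideal $\fp$ of $\mathcal H[1/p]$.

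In the limit the norm of $v$ is $1$, so the Iwahori--Hecke algebra becomes $E[\ZZ^{2N}]\rtimes S_{2N}$. Where the resultant of $P_v$ and $P'_v$ is non-zero, the map
$$\GG_m^{2N}/(S_{m_v}\times S_{2N-m_v})\to\GG_m^{2N}/S_{2N}$$
is \'etale and preserves stabilizers. Hence, modulo $\fm_\Omega$, a power of the product of the resultants acts on cohomology with finite rank, and the localization at $\fp$ is the same as for $Q=\emptyset$. In particular a Hecke operator projects onto this localization. Lifting that idempotent on a minimal complex gives an exact triangle
$$C_c\longrightarrow C\longrightarrow C_\partial$$
of perfect complexes over $\Omega$. Setting $x_v=0$ gives the triangle for $Q\setminus\{v\}$. By (A2), $C_c$ is represented by free modules in degrees $\le d$, and $C$ by free modules in degrees $\ge d$. Therefore
$$M=M_Q=\mathrm{im}\big(H^d(C_c)\to H^d(C)\big)$$
is a finite torsion-free $\Omega$-module, and it surjects onto $M_{Q'}$ for $Q'\subset Q$. Moreover:
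\begin{equation}\label{free}
\begin{gathered}
\text{away from the support of $C_\partial$ in the Hecke algebra,}\\
\text{$C_c\simeq C\simeq M[-d]$ and $M$ is flat over $\Omega$.}
\end{gathered}
\end{equation}
We call $\sigma_0$ \textbf{pro-automorphic} if $M_Q\ne0$ for some level and some $Q$. It lies on a family if and only if $M_\emptyset\ne0$ for some level.

\begin{prop}\label{RtoT}
The $\Omega$-algebra $R_0$ acts on $M$, with traces of Frobenius elements acting as Hecke operators. The group $\mathcal G=\prod_\nu G_{\widetilde F}$ acts $R_0$-linearly on $M$, and each $g\in\mathcal G$ is killed by its characteristic polynomial on $W(\sigma)$.
\end{prop}
\begin{proof}
Define $\TT_\nu$ like $\TT$ at level $Q_\nu$, inverting also the resultants of $P_v(q^aX)$ and $P'_v(X)$ for $a=0,\pm1$, where $q$ is the norm of $v_\nu$. Localize it at the residual eigensystem. It is reduced with dense classical points. By (A2), the action of $\mathcal H$ on $M$ factors through $\prod\TT_\nu$, and the relations of (A4) hold on $M$.

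Let $\cE_\nu$ be the image of $\TT_\nu[G_F]$ in the product of the classical representations. It satisfies all trace identities of $2N\times2N$ matrices with transposition. By local-global compatibility, once the resultants are inverted, $t_v$ acts by the universal character on the part cut out by $P_v$ and trivially on the other part.

For $w\in\cW$, the de Rham parts of the graded pieces become semistable over one finite extension and have bounded Hodge--Tate weights. Take the annihilator in $\mathcal O[[G_{F_w}]]$ of all representations with these two properties, and let $I_j\subset\Lambda[[G_{F_w}]]$ be its twist by the $j$-th universal character. Then $I_1I_2\cdots$ maps to zero in $\cE_\nu$. Conversely, by \cite{Li} and (G3), an Artinian lift of $\sigma_0$ killed by this product is ordinary.

The algebras $\TT_\nu$ and $\cE_\nu$ have boundedly many generators (compare \cite[\S2]{NT}). So they have limits $\TT_\infty$ and $\cE_\infty$, the group $\Gamma$ maps to $\cE_\infty^\times$, and all the relations above persist. Let $\widehat\TT$ be the completion of $\TT_\infty[1/p]$ at $\fp$; it acts on $M$. By Procesi's argument with the Reynolds operator \cite{Pr}, $\widehat\TT$ is the ring of orthogonal invariants on the scheme of representations of $\cE_\infty\otimes\widehat\TT$ that respect trace and involution. The completion of this scheme at $\sigma_0$ carries a lift of the kind considered in Section \ref{S2}. Taking invariants gives $R_0\to\widehat\TT$.
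\end{proof}

\subsection{The boundary}
The boundary cohomology is built from that of the Borel--Serre strata $X_\bP$, where $\bP=\bM\bN$ and
$$\bM=\GL_{m_1}\times\dots\times\GL_{m_s}\times\UU(N',N'),\qquad s\ge1 .$$
At infinite level at $p$, the cohomology of $X_\bP$, with or without compact supports, is induced from that of $\bM$. Filter the induction by the Bruhat cells $\bP\omega\bQ$. The ordinary part of the contribution of a cell is computed on its integral points; see \cite{Hau} and \cite[\S2.3]{CN}. By Shapiro's lemma it is a finite sum of cohomologies of compact open subgroups of ${}^\omega\bQ\cap\bP$.

Apply Hochschild--Serre to ${}^\omega\bQ\cap\bN$, which acts trivially on the cohomology of $\bM$. The group ${}^\omega\bU\cap\bN$ contributes only its top degree to the ordinary part. After inverting $p$, the group ${}^\omega\bL\cap\bN$ replaces $V$ by finitely many algebraic representations, by Kostant's theorem. At the places in $Q$ we use the usual geometric lemma. Consequently $C_\partial$ is an iterated extension of shifted tensor products of patched ordinary complexes for the factors of the groups $\bM$. The parabolic subgroups are the ${}^\omega\bQ\cap\bM$, and the weights are restrictions of ours, up to algebraic characters.

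We will need more in the case where there are two layers at each $w$, and $\bM=\GL_N$ carries the eigensystem $\bigoplus\tau_i$. On a given cell, $\GL_N(F_w)$ meets the two blocks of $\bL$ in blocks of sizes $j$ and $N-j$. Its central character is then $\kappa_{w,1}^j\kappa_{w,2}^{N-j}$ up to a locally algebraic character. Comparing with $\det(\bigoplus\tau_i)$ and using (G3), we get $j=N$ on $\cW_1$ and $j=0$ on $\cW_2$. So only one cell contributes. Its contribution is the usual cohomology of $\GL_N$, with coefficients in an algebraic representation twisted by a character of the determinant, shifted by $\dim({}^\omega\bU\cap\bN)=d/2$. The same holds for $\bigoplus\tau_i^*$.

\begin{prop}\label{bdry}
Let $\fz$ be a prime of $R_0$ in the supports of both $M$ and $C_\partial$.
\begin{enumerate}
\item[(i)] The prime $\fz$ is not elliptic.
\item[(ii)] If $\{i\}$ and $\{i^*\}$ are its only classes not stable under $*$, and $N-n_i\ge2$, then the subsum omitting $i$ is pro-automorphic.
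\item[(iii)] If $k=1$, there are two layers at each $w$, and $\tau_1=r\otimes\psi$ with $r$ de Rham and $\psi$ a character, then $r$ is attached to a regular algebraic cuspidal representation.
\end{enumerate}
\end{prop}
\begin{proof}
Some prime of the Hecke algebra of some $\bM$ lies above $\fz$ and in the support of one of the tensor products. Since the exponents in (A3) are bounded, the determinants pass to the limit, and the Satake transform gives
$$\sigma_\fz=\bigoplus_{j=1}^s(\rho_j\oplus\rho_j^*)\oplus\sigma' .$$
As $\sigma_\fz$ is multiplicity-free, (i) follows.

In (ii) we must have $\bM=\GL_{n_i}\times\UU(N',N')$. Then $\sigma'$ lies in the support of a patched complex of $\UU(N',N')$, localized at the subsum $\sigma_0'$ omitting $i$. All constituents of $\sigma'$ are stable under $*$, so by the argument for (i) it is not in the support of the boundary of that group. By (\ref{free}) the corresponding module $M'$ is non-zero. Since Sen polynomials interpolate, $\sigma_0'$ has the Sen weights prescribed by the parabolic subgroup and the weight defining $M'$. By (G3), these data are therefore the ones attached to $\sigma_0'$.

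In (iii) we have $\bM=\GL_N$. Reduce modulo $\fm_\Omega$ and use the discussion before the proposition. After twisting, $r$ or $r^*$ occurs in the cohomology of $\GL_N$ with algebraic coefficients in characteristic zero. By Franke's theorem \cite{Fr} it is a sum of representations attached to regular algebraic cuspidal representations, and it is irreducible.
\end{proof}

The next proposition is where the cuspidality of $\pi$ produces a family.

\begin{prop}\label{Eis}
Let $\pi$ be a regular algebraic cuspidal representation of $\GL_N(\AA_F)$ and $\psi$ a $p$-adic character. Assume that $\sigma_0$ is good, with $\bigoplus\tau_i=\rho_{\pi,\iota}\otimes\psi$ and two layers at each $w$. Then $\sigma_0$ lies on a family.
\end{prop}
\begin{proof}
Take $Q=\emptyset$ and a small level, and suppose that $M=0$. Then the map $C_c\to C$ is zero, so $H^{d-1}(C_\partial\otimes A)=H^d(C_c)\otimes A$ for every $\widehat\Lambda$-module $A$. Thus, for every first order deformation of the weight, the Bockstein map
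$$H^{d-1}(C_\partial\otimes E)\to H^d(C_\partial\otimes E)$$
vanishes. For the Siegel parabolic $\bP$, the map $H_c^*(X_\bP)\to H^*(X_\bP)$ factors through the cohomology of the boundary. Cuspidal classes come from compact support. Hence the Bockstein map also vanishes on the $\pi$-part of the cohomology of $\GL_N$ in degree $d/2-1$.

Deform the weight by an additive character of $(\mathcal O_F\otimes\ZZ_p)^\times$ that is non-zero on $\mathcal O_F^\times$. On $\GL_N$ the Bockstein map is then the cup product with a non-zero class of $\mathfrak u=\Hom(\mathcal O_F^\times,E)$, pulled back by the determinant. The $\pi$-part of the cohomology has the form $H'\otimes\bigwedge^*\mathfrak u$, where $H'$ is non-zero in each degree from $q_0=fN(N-1)/2$ to $q_0+(N-1)f$, and $\dim\mathfrak u=f-1$. So the cup product is non-zero on each degree from $q_0$ to $q_0+Nf-2$. This range contains $d/2-1=q_0+Nf/2-1$, a contradiction.
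\end{proof}

\section{Removing a Constituent}\label{S4}

In this section we use the Galois action on $M$ to show that the primes found in Proposition \ref{geom}(ii) come from the boundary.

\begin{theo}\label{remove}
Let $\sigma_0$ be good, complete and balanced, with all $n_i\ge2$, and assume that it lies on a cuspidal family.
\begin{enumerate}
\item[(i)] If $k\ge2$, every subsum omitting one index is pro-automorphic.
\item[(ii)] If $k=1$, there are two layers at each $w$, and $\tau_1=r\otimes\psi$ with $r$ de Rham and $\psi$ a character, then $r$ is attached to a regular algebraic cuspidal representation.
\end{enumerate}
\end{theo}

Choose $Q$ as in Proposition \ref{geom}. Since $M$ is non-zero and torsion-free over $\Omega$, its support is a union of components $\cY_\cP$. Let $\xi$ be a geometric generic point of one of them, and $M_\xi$ the fibre of $M$. Let $\GG_\xi$ be the Zariski closure of the image of $\mathcal G$ on the $\sigma_\xi^\gamma$, on $\epsilon$ and on $M_\xi$.

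The primes of $Q$ have degree one and distinct residue characteristics. So each inertia group above them acts non-trivially on only one $\sigma^\gamma$, and every $\gamma\in\Phi$ occurs. As $\xi$ is large, Lemma \ref{Lie} shows that $\GG_\xi$ surjects onto $H_\xi^\Phi\times\GG_m$, where $H_\xi$ is the product of the general linear groups of the constituents $\sigma_I$, $I\in\cP$, of $\sigma_\xi$. By Proposition \ref{RtoT}, every element of $\GG_\xi$, and hence of $\Lie\GG_\xi$, is killed on $M_\xi$ by its characteristic polynomial on $W(\sigma_\xi)$. So the kernel of the surjection is unipotent, and the weights of a Levi factor on $M_\xi$ are weights of $W(\sigma_\xi)$. These weights are minuscule. Therefore, under a Levi factor, $M_\xi$ is a sum of constituents of $W(\sigma_\xi)$. The \emph{main constituent} is
$$\bigotimes_{\gamma\in\Phi}\bigotimes_{I\in\cP}\bigwedge\nolimits^{\frac12\dim\sigma_I}\sigma_I^\gamma .$$

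\begin{lemma}\label{mainpiece}
For some $\xi$ the main constituent occurs in $M_\xi$.
\end{lemma}
\begin{proof}
Suppose not, and let $\eta\in\supp M_\emptyset$ lie over the generic point of the cuspidal family. The eigenvalues of $g\in G_{\widetilde F}$ on the fibre of $M_\emptyset$ at $\eta$ are specializations of its eigenvalues on the $M_\xi$. So they are eigenvalues of $g$ on $W'$, the sum of the complements of the main constituent over all ways of grouping $\sigma_\eta$ into $*$-stable parts. This remains true at a general cuspidal point $\sigma$ of the family. By Sen's theorem, every Hodge--Tate weight of the $\sigma$-part of interior cohomology is then a weight of $W'$.

The smallest Hodge--Tate weight of $W(\sigma)$ has multiplicity one, and comes from the first $N$ weights of each $\sigma^\gamma$. By (G3), these contain exactly half of the weights of each $*$-stable part. So it is not a weight of $W'$, which contradicts (A4).
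\end{proof}

\begin{proof}[Proof of Theorem \ref{remove}]
Fix $i$ and put $a=a_i\ge3$. Let $\cY_\cP$ be a component as in Lemma \ref{mainpiece}, and $\fz\in\cY_\cP$ the prime of Proposition \ref{geom}(ii). By Proposition \ref{bdry} it is enough to show that $\fz\in\supp C_\partial$. Suppose not, and localize everything at $\fz$. Then $M$ is Cohen--Macaulay by (\ref{free}). As $R_0$ is reduced, $M$ embeds in the product of the $M_\xi$.

We first construct operators on $M$, by an argument with Lie algebras related to that of \cite{Ne}. Let $\mathfrak L\subset\cE^\Phi\times\End_{R_0}(M)$ consist of the pairs that lie in $\Lie\GG_\xi$, with trivial $\epsilon$-component, for every $\xi$. It is a Lie algebra over $R_0$ and contains the logarithms of the inertia elements. Since $\fz$ is large, it surjects onto $\cE^\Phi$.

Choose $X\in\mathfrak L$ above a diagonal element whose entries lie in $E$ and are linearly independent over $\QQ$. Its characteristic polynomial on $W$ has distinct roots in $E$ and kills $M$. So $M$ is the direct sum of eigenspaces $M_\theta$, indexed by the weights $\theta$ of $W$. If $Z$ is in the nilpotent kernel of $\Lie\GG_\xi\to\Lie(H_\xi^\Phi\times\GG_m)$ and commutes with $X$, then $X+Z$ is killed by the same polynomial, so $Z=0$. Thus this kernel has no zero weight, and hence no weight in the root lattice of $H_\xi^\Phi$. It follows that an eigenvector of $\ad X$ in $\Lie\GG_\xi$ whose eigenvalue is a root of $H_\xi^\Phi$ lies in the Levi factor containing $X$.

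Let $\theta_0$ be the weight given, for every $\gamma$, by the basis vectors of $\tau_i^*$ and of the $\tau_j$ with $j\ne i$. Replace the basis vectors of $\tau_i^*$ by those of $\tau_i$, one vector and one $\gamma$ at a time. This gives weights $\theta_0,\dots,\theta_{2a}$, which belong to the main constituent at every $\xi$. Put $M_j=M_{\theta_j}$. These modules are non-zero by the choice of $\cP$.

For $\beta\in R_{ii^*}$, multiply the matrix unit of the $j$-th replacement by $\beta$ and lift it to an eigenvector of $\ad X$ in $\mathfrak L$. This defines $\beta:M_{j-1}\to M_j$. In the same way $\beta'\in R_{i^*i}$ defines $M_j\to M_{j-1}$. At each $\xi$ the indices $i$ and $i^*$ are in one class, so these operators act through the Levi factor. There they are multiplication by $\beta$ and $\beta'$ on the multiplicity space of the main constituent. Hence they commute with each other, and the composite of $\beta$ and $\beta'$ is multiplication by $\beta\beta'\in R_0$.

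The $a+1$ generators of $R_{ii^*}$ and the $a$ generators of $R_{i^*i}$ now give Koszul complexes
$$0\to M_0\to M_1^{a+1}\to\dots\to M_a^{a+1}\to M_{a+1}\to0,$$
$$0\to M_{2a}\to M_{2a-1}^{a}\to\dots\to M_{a+1}^{a}\to M_a\to0 .$$
They are exact away from the ideal $I=R_{ii^*}R_{i^*i}$, because there one of the generators acts invertibly. By Proposition \ref{geom}(i) and the Cohen--Macaulay property, every $M_j$ has $I$-depth at least $2a-1>a+1$. Taking local cohomology along $I$ shows that both complexes are exact. Therefore $M_{a+1}=R_{ii^*}M_a$ and $M_a=R_{i^*i}M_{a+1}$, so $M_a=IM_a$. Since $I\subset\fz$, Nakayama's lemma gives $M_a=0$, a contradiction.
\end{proof}

\section{Irreducibility of Automorphic Galois Representations}\label{S5}

In this section we prove Theorem \ref{main} by induction on $n$. We may make any cyclic base change of prime degree to a CM field. Indeed, if $\pi$ does not stay cuspidal, then it is automorphically induced \cite{AC}. In that case $\rho=\rho_{\pi,\iota}$ is induced from a representation that is irreducible by induction and whose conjugates have disjoint Hodge--Tate weights, so $\rho$ is irreducible. In particular we may assume that the base field is a CM field $F$.

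The weights of $\rho$ on a maximal torus of the monodromy group of $\rho\oplus\epsilon$ are distinct, by regularity and Sen's theorem. They remain distinct on the connected kernel of $\epsilon$. Otherwise two of them would differ by a power of $\epsilon$, with a non-zero integer exponent by the Hodge--Tate property, and this contradicts the Jacquet--Shalika bound \cite{JS}. By \cite{Bo}, the identity component of the closure of $\rho(\ker\epsilon)$ therefore contains elements with distinct eigenvalues. So after adjoining a root of unity of $p$-power order we may assume:
\begin{equation}\label{irr}
\rho=r_1\oplus\dots\oplus r_k,\quad\text{with each $r_i$ irreducible on $\ker\epsilon$.}
\end{equation}
We suppose that $k\ge2$. From now on all extensions will be linearly disjoint from the field cut out by $\rho\oplus\epsilon$, so they preserve (\ref{irr}) and the cuspidality of $\pi$. Adjoining three suitable imaginary quadratic fields, split at $p$ and ramified at new primes, puts us in the setting of Section \ref{S2}. The partition of $\cW$ comes from a real quadratic subfield in which $p$ splits.

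\subsection{Choosing a twist}
Let $\chi_0$ be a character of $G_{F_0}$ of prime order greater than $n^2$, ramified only at one new split place. Let $m>\max(k,3)$ be a prime. Let $L$ be the compositum of $F$ with two real cyclic fields of degrees $3$ and $m$, in which $p$ splits, each ramified at one further new prime that splits in $F_0$. Add the new primes to $S$, and write
$$\Gal(L/F)=G_1\times G_2,\qquad G_1=\ZZ/3,\quad G_2=\ZZ/m,\qquad F'=L^{G_1}.$$
Let $\psi=\chi_0\langle\epsilon\rangle^s\psi_0$, where $\psi_0$ is a character of the anticyclotomic $\ZZ_p^{[L^+:\QQ]}$-extension of $L$. We take $(s,\psi_0)$ \emph{very general}, that is, outside countably many proper analytic subsets.

Choose distinct $\gamma_1,\dots,\gamma_k\in G_2$. We define points $\sigma^L$, $\sigma^{F'}$ and $\sigma^F$ over the three fields by
$$\tau_i^L=r_i\otimes\psi,\qquad\tau_i^{F'}=r_i\otimes\Ind_L^{F'}\psi^{\gamma_i},\qquad\tau_i^F=r_i\otimes\Ind_L^F\psi .$$
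Subsums are denoted by a subscript $J$. Note that
$$\sigma^F=\Ind_L^F\sigma^L=\Ind_{F'}^F\sigma^{F'}.$$

The point $\sigma^L$ has the two layers $\rho\otimes\psi$ and $(\rho\otimes\psi)^*$. At a $p$-adic place $w$ of $F$, the layers of $\bigoplus\tau_i^F$ are indexed by the places of $L$ above $w$, which we identify with $G_1\times G_2$. We order them lexicographically. On $G_1$ we use the order $0<1<2$ at \emph{every} $w$. On $G_2$ we use a fixed order if $w\in\cW$, and its reverse otherwise. By duality and (G3), this orders all the layers of $\sigma^F$. The layers of $\sigma^{F'}$ get the induced order.

\begin{lemma}\label{twist}
The three points are good. The point $\sigma^{F'}$ is complete and balanced. The point $\sigma^F$ is complete, and it is balanced if $r_i^c\simeq r_i^\vee\otimes\epsilon^{1-n}$ for all $i$.
\end{lemma}
\begin{proof}
Choose $g\in G_L\cap\ker\epsilon$ such that $\rho(g)$ and $\rho^*(g)$ each have distinct eigenvalues, and such that the image of $g$ in the anticyclotomic group has trivial stabilizer in $\Gal(L/F)$. Multiplying $g$ by an inertia element at the conductor of $\chi_0$ makes the eigenvalues of $\rho\chi_0$ disjoint from those of $(\rho\chi_0)^*$. For very general $\psi_0$, the eigenvalues of $\sigma^F(g)$ are then distinct. With Mackey's criterion this gives (G1).

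Fix any new prime $\ell$ that splits completely in $L$. At a place above $\ell$ or $S\setminus\{p\}$, after a finite extension, $\sigma^F$ is a sum of unramified twists of $\rho$ and $\rho^*$. Two summands either coincide or have twisting characters whose ratio varies with $(s,\psi_0)$. So (G2) follows from the genericity of $\rho$. Condition (G3) follows from genericity at $p$ and the choice of $(s,\psi_0)$.

For $0\neq\delta\in G_1\times G_2$, compute the Euler characteristic of $\Hom(r_j\psi^\delta,r_i\psi)$ over $L$ by (\ref{GW}). The layer of $\psi$ precedes that of $\psi^\delta$ at one half of the embeddings if $\delta\in G_2$. For the two other values of the $G_1$-component of $\delta$, it does so at two thirds and at one third of them. So the Euler characteristic is $0$ in the first case, and $\pm fm\dim r_i\dim r_j$ in the other two.

By Shapiro's lemma, the Selmer groups of weight $ij$ for $\sigma^{F'}$ are sums of these over the coset $\gamma_j-\gamma_i+G_1$, which does not contain $0$. The total is zero and one term is positive. For $\sigma^F$ we sum over all $\delta$. Again there is a positive term, and the total is the Euler characteristic of $\Hom(r_j,r_i)$. Under the last hypothesis, complex conjugation shows that this equals the Euler characteristic of $\Hom(r_i,r_j)$, which is its negative.
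\end{proof}

\begin{lemma}\label{start}
The point $\sigma^F$ is automorphic.
\end{lemma}
\begin{proof}
By Proposition \ref{Eis}, $\sigma^L$ lies on a family. The points $\sigma^L$ and $\sigma^F$ have the same weight space, and the weights that are classical for $\sigma^F$ are dense and classical for $\sigma^L$. Apply automorphic induction \cite{AC} at these weights, and then Lemma \ref{closure} to the induced determinant.
\end{proof}

\subsection{Descent}
We descend in two situations. In the first, $F_1=F$, $F_2=F'$ and $\sigma_2=\sigma_J^{F'}$. In the second, $F_1=F'$, $F_2=L$, and $\sigma_2$ has the single pair of constituents $r_i\psi^{\gamma_i}$ and $(r_i\psi^{\gamma_i})^*$, where $\dim r_i\ge2$. Put $\sigma_1=\Ind_{F_2}^{F_1}\sigma_2$; this is $\sigma_J^F$ or $\sigma^{F'}_{\{i\}}$. The weight ring $\widehat\Lambda_1$ of $\sigma_1$ is a formally smooth quotient of the weight ring $\widehat\Lambda_2$ of $\sigma_2$.

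\begin{lemma}\label{units}
Let $\eta$ be a prime of the ring $R_0$ of $\sigma_2$ that contains all $x_v$ and lies over the generic point of $\Spec\widehat\Lambda_1$ or $\Spec\widehat\Lambda_2$. Then $\eta$ is elliptic.
\end{lemma}
\begin{proof}
Otherwise take the determinant of a constituent whose class is not stable under $*$. This character is unramified outside $S$. By class field theory, the product of its components at $p$ is trivial on a subgroup of finite index of the units $u$ of $F_2^+$. Up to a constant, this product is a monomial in the universal characters. Over $\widehat\Lambda_1$, each universal character is evaluated at an embedding of
$$u'=\prod_i\gamma_i(u)^{\pm\dim r_i}$$
or its inverse, where $i$ runs over the indices with $i$ or $i^*$ in the class. The $\gamma_i$ are distinct, and the units contain the regular representation of $G_2$. So $u'$ has infinite order for a suitable $u$, and we get a non-trivial relation on $\Spec\widehat\Lambda_1$, hence also on $\Spec\widehat\Lambda_2$.
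\end{proof}

\begin{lemma}\label{descent}
\begin{enumerate}
\item[(i)] If $\sigma_2$ is pro-automorphic, then it is automorphic.
\item[(ii)] If $\sigma_1$ is pro-automorphic, then it lies on a family whose generic representation has only $*$-stable constituents, and which has the following property: if that representation is irreducible, then $\sigma_2$ is automorphic.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), the support of $M$ surjects onto $\Spec\Omega$, so it contains a prime $\eta$ as in Lemma \ref{units}. By Proposition \ref{bdry}(i) and (\ref{free}), $\eta\in\supp M_\emptyset$. Now use Lemma \ref{closure}.

For (ii), apply Remark \ref{variant} to $\sigma_2$, with $\Lambda'=\widehat\Lambda_1$. Enlarge the resulting set of primes of $F_1$ so that $M\neq0$ and Proposition \ref{geom} holds for $\sigma_1$. Induction of representations gives a morphism from $\Spec R_0$ for $\sigma_2$ to $\Spec R_0$ for $\sigma_1$. It is finite, since the eigenvalues of $\sigma$ are among those of $\Ind\sigma$. It preserves partitions, by Mackey's criterion.

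The support of $M$ contains some $\cY_\cP$ for $\sigma_1$. By Proposition \ref{geom}(i), it therefore contains the image of the component $\cY_\cP$ for $\sigma_2$. The locus in the latter where all $x_v$ vanish has dimension at least $\dim\widehat\Lambda_1$ and is finite over $\widehat\Lambda_1$. So it contains a prime $\eta$ as in Lemma \ref{units}. As in (i), the image of $\eta$ lies in $\supp M_\emptyset$, and so determines a family through $\sigma_1$ with generic representation $\Ind\sigma_\eta$.

Assume that this is irreducible. On a finite cover of the family, its restriction to $G_{F_2}$ is the sum of the conjugates of a determinant that specializes to $\sigma_2$. A general classical point is irreducible, hence cuspidal, and is invariant under twisting by the characters of $\Gal(F_2/F_1)$. By \cite{AC} its base change is the sum of the conjugates of one cuspidal representation. So our determinant is classical at these points, and Lemma \ref{closure} applies.
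\end{proof}

Say that $r_i$ is \emph{automorphic over $L$} if $r_i|_{G_L}$ is attached to a regular algebraic cuspidal representation.

\begin{prop}\label{middle}
If $\sigma_J^{F'}$ is automorphic, then $r_i$ is automorphic over $L$ for every $i\in J$.
\end{prop}
\begin{proof}
Fix $i$ and use induction on $\#J$. We may assume that $\sigma_J^{F'}$ lies on a cuspidal family. If $\#J\ge2$, Lemma \ref{twist}, Theorem \ref{remove}(i) and Lemma \ref{descent}(i) let us remove an index other than $i$. Let $J=\{i\}$. If $r_i$ is a character we use class field theory. Otherwise we apply Lemma \ref{descent}(ii) to $L/F'$, where the generic representation is necessarily irreducible, and then Theorem \ref{remove}(ii).
\end{proof}

\subsection{The main result}

\begin{proof}[Proof of Theorem \ref{main}]
It suffices to show that every $r_i$ is automorphic over $L$. Indeed, the cuspidal representation $\pi_L$ then agrees almost everywhere with an isobaric sum of $k\ge2$ cuspidal representations, contrary to \cite{JS}.

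By Lemma \ref{start}, it is enough to prove the following by induction on $\#J$: if $\sigma_J^F$ is automorphic, then $r_i$ is automorphic over $L$ for all $i\in J$. We may assume that $\sigma_J^F$ is not the sum of two automorphic subsums. Then it lies on a family, and by Lemma \ref{closure} every family through it is cuspidal. Take the family given by Lemma \ref{descent}(ii) for $F'/F$. If its generic representation is irreducible, then $\sigma_J^{F'}$ is automorphic and Proposition \ref{middle} finishes the proof. So suppose that it is reducible; in particular $\#J\ge2$.

Assume first that $r_i^c\simeq r_i^\vee\otimes\epsilon^{1-n}$ for all $i$. Then $\sigma_J^F$ is balanced. By Theorem \ref{remove}(i), Lemma \ref{descent}(ii) and Lemma \ref{closure}, every $\sigma^F_{J\setminus\{j\}}$ is automorphic, and the induction on $\#J$ applies. The induction on $n$ was used only to arrange (\ref{irr}). So we have proved the following in all dimensions and over all CM fields: a generic $\rho_{\pi,\iota}$ is irreducible if its constituents are conjugate self-dual in this sense and irreducible on $\ker\epsilon$.

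Now consider the general case. Each constituent of the generic representation of our family is stable under $*$. It is also irreducible on $\ker\epsilon$: its constituents on that subgroup are permuted transitively by $G_F$, but they specialize to disjoint sums of the $\tau_x$, which are $G_F$-invariant. Both properties pass to a general cuspidal point of the family, and such a point is generic by \cite{Ca}. By the previous paragraph it is irreducible. So the generic representation of the family cannot be reducible, and the proof is complete.
\end{proof}

Corollary \ref{cor1} follows, as explained in the introduction.

\begin{proof}[Proof of Corollary \ref{cor2}]
The representation $\rho=\rho_{\pi,\iota}$ is irreducible of prime dimension, with distinct Hodge--Tate weights. So either the identity component of its monodromy group acts irreducibly, or $\rho$ is induced from an algebraic Hecke character of an extension of degree $n$. Such an extension has a real place, so the character would have the same weight at all embeddings, contradicting regularity. Hence the derived Lie algebra acts irreducibly. By \cite[Theorem 1.6]{Ka} it is $\mathfrak{sl}_n$ or it preserves a bilinear form. In the second case the form is unique up to a scalar, so $\rho\simeq\rho^\vee\otimes\chi$ for a de Rham character $\chi$. By strong multiplicity one, $\pi$ would then be essentially self-dual.
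\end{proof}

\begin{thebibliography}{99}
\bibitem{AHTW1} L. A'Campo, B. Hevesi, J. Thorne, D. Whitmore, \emph{Local-global compatibility of automorphic Galois representations over CM fields at $p$}, arXiv:2607.11763.
\bibitem{AHTW2} L. A'Campo, B. Hevesi, J. Thorne, D. Whitmore, \emph{Adjoint Bloch--Kato Selmer groups of regular algebraic automorphic Galois representations}, arXiv:2607.11769.
\bibitem{Al} P. Allen, \emph{Deformations of polarized automorphic Galois representations and adjoint Selmer groups}, Duke Math. J. 165 (2016).
\bibitem{ACC} P. Allen et al., \emph{Potential automorphy over CM fields}, Ann. of Math. 197 (2023).
\bibitem{AC} J. Arthur, L. Clozel, \emph{Simple algebras, base change, and the advanced theory of the trace formula}, Ann. of Math. Stud. 120, 1989.
\bibitem{BC} J. Bella\"iche, G. Chenevier, \emph{The sign of Galois representations attached to automorphic forms for unitary groups}, Compos. Math. 147 (2011).
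\bibitem{BH} G. B\"ockle, C.-Y. Hui, \emph{Weak abelian direct summands and irreducibility of Galois representations}, Math. Ann. (2025).
\bibitem{Bo} F. Bogomolov, \emph{Sur l'alg\'ebricit\'e des repr\'esentations $\ell$-adiques}, C. R. Acad. Sci. Paris 290 (1980).
\bibitem{Ca} A. Caraiani, \emph{Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. 161 (2012); \emph{Monodromy and local-global compatibility for $l=p$}, Algebra Number Theory 8 (2014).
\bibitem{CN} A. Caraiani, J. Newton, \emph{On the modularity of elliptic curves over imaginary quadratic fields}, arXiv:2301.10509.
\bibitem{CHT} L. Clozel, M. Harris, R. Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES 108 (2008).
\bibitem{Dai} B. Dai, \emph{Irreducibility of polarized automorphic Galois representations of type $G_2$}, arXiv:2611.39157.
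\bibitem{DHKZ} P. Daniels, P. van Hoften, D. Kim, M. Zhang, \emph{Igusa stacks and the cohomology of Shimura varieties II}, arXiv:2603.24921.
\bibitem{FW} Z. Feng, D. Whitmore, \emph{Irreducibility of polarized automorphic Galois representations in infinitely many dimensions}, preprint, 2025.
\bibitem{Fr} J. Franke, \emph{Harmonic analysis in weighted $L_2$-spaces}, Ann. Sci. \'ENS 31 (1998).
\bibitem{Ha} M. Harris, \emph{Potential automorphy of odd-dimensional symmetric powers of elliptic curves and applications}, Progr. Math. 270 (2009).
\bibitem{HLTT} M. Harris, K.-W. Lan, R. Taylor, J. Thorne, \emph{On the rigid cohomology of certain Shimura varieties}, Res. Math. Sci. 3 (2016).
\bibitem{Hau} J. Hauseux, \emph{Parabolic induction and extensions}, Algebra Number Theory 12 (2018).
\bibitem{Hui} C.-Y. Hui, \emph{Monodromy of subrepresentations and irreducibility of low degree automorphic Galois representations}, J. Lond. Math. Soc. 108 (2023).
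\bibitem{JS} H. Jacquet, J. Shalika, \emph{On Euler products and the classification of automorphic representations I, II}, Amer. J. Math. 103 (1981).
\bibitem{Ka} N. Katz, \emph{Exponential sums and differential equations}, Ann. of Math. Stud. 124, 1990.
\bibitem{La} J.-P. Labesse, \emph{Changement de base CM et s\'eries discr\`etes}, in On the stabilization of the trace formula, International Press, 2011.
\bibitem{LLZ} K.-W. Lan, R. Liu, X. Zhu, \emph{De Rham comparison and Poincar\'e duality for rigid varieties}, Peking Math. J. 6 (2023).
\bibitem{Li} T. Liu, \emph{Torsion $p$-adic Galois representations and a conjecture of Fontaine}, Ann. Sci. \'ENS 40 (2007).
\bibitem{Mok} C. P. Mok, \emph{Endoscopic classification of representations of quasi-split unitary groups}, Mem. Amer. Math. Soc. 235 (2015).
\bibitem{Ne} J. Nekov\'a\v r, \emph{Eichler--Shimura relations and semisimplicity of \'etale cohomology of quaternionic Shimura varieties}, Ann. Sci. \'ENS 51 (2018).
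\bibitem{NT} J. Newton, J. Thorne, \emph{Adjoint Selmer groups of automorphic Galois representations of unitary type}, J. Eur. Math. Soc. 25 (2023).
\bibitem{Pan} L. Pan, \emph{The Fontaine--Mazur conjecture in the residually reducible case}, J. Amer. Math. Soc. 35 (2022).
\bibitem{PT} S. Patrikis, R. Taylor, \emph{Automorphy and irreducibility of some $l$-adic representations}, Compos. Math. 151 (2015).
\bibitem{Pr} C. Procesi, \emph{The invariant theory of $n\times n$ matrices}, Adv. Math. 19 (1976); \emph{A formal inverse to the Cayley--Hamilton theorem}, J. Algebra 107 (1987).
\bibitem{Ri} K. Ribet, \emph{Galois representations attached to eigenforms with Nebentypus}, Lecture Notes in Math. 601, 1977.
\bibitem{Sc} P. Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. 182 (2015).
\bibitem{Sh1} A. Shavali, \emph{On the image of automorphic Galois representations}, arXiv preprint, 2025.
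\bibitem{Sh2} A. Shavali, \emph{Irreducibility and monodromy of automorphic Galois representations of $\GL(4)$}, arXiv:2603.19768.
\bibitem{Shin} S. W. Shin, \emph{On the cohomological base change for unitary similitude groups}, appendix to a paper of W. Goldring, Compos. Math. 150 (2014).
\bibitem{Th1} J. Thorne, \emph{On the automorphy of $l$-adic Galois representations with small residual image}, J. Inst. Math. Jussieu 11 (2012).
\bibitem{Th2} J. Thorne, \emph{On the vanishing of adjoint Bloch--Kato Selmer groups of irreducible automorphic Galois representations}, Pure Appl. Math. Q. 18 (2022).
\bibitem{VdB} M. Van den Bergh, \emph{Cohen--Macaulayness of semi-invariants for tori}, Trans. Amer. Math. Soc. 336 (1993).
\bibitem{Va} I. Varma, \emph{Local-global compatibility for regular algebraic cuspidal automorphic representations when $\ell\ne p$}, Forum Math. Sigma 12 (2024).
\bibitem{We} T. Wedhorn, \emph{Congruence relations on some Shimura varieties}, J. Reine Angew. Math. 524 (2000).
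\end{thebibliography}

\end{document}
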